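# Weak ε-nets of size $\varepsilon^{-2d/3-O(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite set in $\mathbb R^d$ has a weak $\frac1r$-net for convex sets of size $O(r^{\lfloor 2d/3\rfloor+4})$. All previous general upper bounds had exponent $d-O(1)$. For sets with polynomially bounded integer coordinates we obtain the exponent $\lceil d/2\rceil+o(1)$, and show that it is optimal in $\mathbb R^2$ and $\mathbb R^4$. We also improve the lower bounds, to $r^{\sqrt{2d}-O(1)}$ in $\mathbb R^d$ and to $r\log^{2-o(1)}r$ in the plane.

## 1. Introduction

A *weak $\frac1r$-net* for a finite set $P\subset\mathbb R^d$ is a set that meets every convex set containing at least $|P|/r$ points of $P$. Let $f(P,r)$ be the least size of such a net, and let $f_d(r)=\sup_P f(P,r)$. Alon, Kalai, Matoušek and Meshulam [2] called the estimation of $f_d(r)$ "one of the truly important open problems in combinatorial geometry".

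**Known upper bounds.** Alon, Bárány, Füredi and Kleitman [1] proved that $f_d(r)$ is finite. Chazelle, Edelsbrunner, Grigni, Guibas, Sharir and Welzl [5] proved $f_d(r)\le r^d\log^{O(1)}r$; see also [12]. The best bounds are due to Rubin [14, 15]. They are $r^{\alpha_d+o(1)}$, where $\alpha_2=3/2$, $\alpha_3=2.558$, $\alpha_4=3.48$ and
$$\alpha_d=\tfrac12\big(d+\sqrt{d^2-2d}\big)=d-\tfrac12-O(1/d)\qquad(d\ge5).$$

**Known lower bounds.** Bukh, Matoušek and Nivasch [4] proved $f_d(r)=\Omega(r\log^{d-1}r)$, which is still the record in the plane. For $d\ge 3$, Bhore, Browne and Zheng [3] recently proved $f_d(r)=\Omega(r^{\gamma_d})$, where $\gamma_d=\frac12\lfloor(\sqrt{8d+25}-1)/2\rfloor=\sqrt{d/2}+O(1)$.

Our main result lowers the coefficient of $d$ in the upper bound. Throughout, $d\ge2$, $r\ge2$, and implicit constants, as well as $c,C>0$, depend only on $d$.

**Theorem 1.** $f_d(r)=O\big(r^{\lfloor 2d/3\rfloor+4}\big)$.

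The proof gives a slightly smaller exponent, which is below $\alpha_d$ for every $d\ge11$. Keller, Smorodinsky and Tardos [9] bound the Hadwiger–Debrunner numbers of the $(p,q)$-theorem by $f_d(Cp^{(q-1)/(q-d)})$. Hence
$$\mathrm{HD}_d(p,q)=O\Big(p^{(\lfloor 2d/3\rfloor+4)\frac{q-1}{q-d}}\Big)\qquad(p\ge q>d).$$

For sets with moderate coordinates we improve Rubin's bounds in every dimension. Write $[N]=\{1,\dots,N\}$.

**Theorem 2.** If $P\subset[N]^d$ with $N\ge2$, then $f(P,r)\le r^{\lceil d/2\rceil}\exp\big(O(\sqrt{\log (rN)})\big)$.

**Theorem 3.** If $s\ge1$ and $d\ge(s^2+5s+2)/2$, then some $P\subset[N]^d$ with $N=r^{O(1)}$ has $f(P,r)=\Omega(r^{s+1})$. In particular $f_4(r)=\Omega(r^2)$ and $f_d(r)=\Omega(r^{\sqrt{2d}-5/2})$.

So for polynomially bounded integer coordinates, the worst-case size is $r^{1+o(1)}$ in the plane and $r^{2+o(1)}$ in $\mathbb R^4$. Theorem 3 asymptotically doubles the exponent of [3]. Finally, we improve the planar lower bound.

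**Theorem 4.** $f_2(r)=\Omega\big(r(\log r/\log\log r)^2\big)$ as $r\to\infty$.

Whether the true exponent grows like $\sqrt d$, like $d$, or in between remains open.

**Idea of the proof of Theorem 1.** By minimax duality it suffices to guess, with good probability, a point lying deep inside an unknown random heavy set $F$. Guessing one input point of $F$ costs a factor $r$ in probability. About $d/2$ points of $F$ already have a convex combination that is deep in $F$. The difficulty is to guess its coefficients, whose orders of magnitude can depend on $F$ in an uncontrolled way.

To control them we intersect $k\approx2d/3$ heavy sets at a time. Dependent random choice makes the $k$ sets independent, and their intersections yield a $k$-dimensional array of points. The key Lemma 7 finds a slice of the array, lying in a single set $F$, whose shape is described by $d+1$ affine functions. All but one of these functions can be computed without knowing $F$. This suffices to guess the coefficients.

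## 2. From deep points to nets

Let $\mu$ be an absolutely continuous probability measure on $\mathbb R^d$. For a Borel set $F$ put
$$\operatorname{dep}_F(z)=\inf\{\mu(F\cap H):H\text{ a closed halfspace containing }z\}.$$
A halfspace containing a point of a simplex contains one of its vertices. So if $\nu\le B\mu|_F$ is a measure of total mass at most 1, then
$$\nu^{d+1}\{(b_0,\dots,b_d):z\in\operatorname{conv}(b_0,\dots,b_d)\}\le(d+1)B\operatorname{dep}_F(z).\tag{1}$$

Given $P$ and $\eta>0$, let $\mu_\eta$ be the law of a uniform point of $P$ plus an independent uniform point of $[-\eta,\eta]^d$. For $Q\subset P$, the thickened hull $\operatorname{conv}Q+[-\eta,\eta]^d$ has measure at least $|Q|/|P|$. Call $\eta$ *admissible* if, whenever some thickened hulls have a common point, so do the original hulls. By compactness every sufficiently small $\eta$ is admissible.

If $P\subset[N]^d$, then $\eta=N^{-C}$ is admissible. Indeed, the hulls are defined by inequalities with integer coefficients of size $N^{O(1)}$. An infeasible system of these has an infeasible subsystem of at most $d+1$ inequalities. By Farkas' lemma and Cramer's rule, the subsystem stays infeasible when relaxed by a sufficiently small power of $1/N$.

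We use two published results.

- **The ε-net theorem [8].** For a probability measure and a class of VC-dimension $v$, some $O(v\varepsilon^{-1}\log(2/\varepsilon))$ sample points meet all members of measure at least $\varepsilon$.
- **Kupavskii [11].** The polytopes in $\mathbb R^d$ with at most $n$ vertices, $n\ge2$, have VC-dimension $O(n\log n)$.

**Lemma 5.** Let $\mu=\mu_\eta$ with $\eta$ admissible, and let $W\ge2$. Suppose that for every random Borel set $F$ with finitely many values, each of measure $1/r$, some point $z$ satisfies $\mathbb E\operatorname{dep}_F(z)\ge1/(rW)$. Then $f(P,r)=O(W\log^5W)$.

*Proof.* In each thickened hull with $|Q|\ge|P|/r$, fix a subset $F$ of measure $1/r$. The vectors $(r\operatorname{dep}_F(z))_F$ form a bounded set in a finite-dimensional space. Apply the minimax theorem to a finite $\frac1{2W}$-dense subset of them. This gives a finitely supported probability measure $\zeta$ with $\int r\operatorname{dep}_F\,d\zeta\ge\frac1{2W}$ for all these $F$.

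Fix $F$. Since $r\operatorname{dep}_F\le1$, there is a power of two $m\le8W$ for which the set $D=\{z:r\operatorname{dep}_F(z)\ge1/m\}$ has
$$\zeta(D)\ge\varepsilon_m:=\frac{cm}{W\log W}.$$
Let $S\subset F$ be a $\frac1m$-net for halfspaces with respect to $r\mu|_F$, with $|S|\le Cm\log W$. By separation, $D\subset\operatorname{conv}S$.

It therefore suffices, for each $m$, to pierce all polytopes with at most $Cm\log W$ vertices and $\zeta$-measure at least $\varepsilon_m$. These have VC-dimension $O(m\log^2W)$, so $O(W\log^4W)$ points suffice. Summing over $m$ pierces the thickened hulls, and admissibility finishes the proof. ∎

## 3. A Ramsey lemma for arrays of points

We need a version of Bollobás's theorem on traces of set systems. The proof is by compression, as in Frankl [7].

**Lemma 6.** Let $G_1,\dots,G_k$ be subgroups of an abelian group $G$ whose sum is direct. Let $A\subset G$ have $|A|<1+3k/2$. Then for some $l$, the set $A$ meets at least $|A|-1$ cosets of $G_l$.

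*Proof.* Choose coset representatives for $\bigoplus G_l$. This identifies $A$ with a subset of $\mathbb Z_{\ge0}^{k+1}$, so that two elements lie in the same coset of $G_l$ exactly when they agree outside coordinate $l$.

Compress $A$ in a coordinate direction: replace its intersection with each line in that direction by an initial segment of the same size. This preserves $|A|$ and does not enlarge any projection that forgets one coordinate. After finitely many compressions $A$ is downward closed. Forgetting coordinate $l$ then loses exactly $|\{a\in A:a_l>0\}|$ elements.

Suppose this number is at least 2 for every $l\le k$. Then $A$ contains the origin, the unit vectors $\mathbf e_1,\dots,\mathbf e_k$, and for each $l\le k$ a vector $\mathbf e_l+\mathbf e_j$, possibly with $j=l$. Each vector of the last kind serves at most two values of $l$. So $|A|\ge1+k+k/2$, a contradiction. ∎

Write $\hat x=(1,x)$. Points are in *general position* if any $d+1$ of them are affinely independent. For $y=(y_1,\dots,y_{2d})$ in general position, define affine functions
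$$u_e^y(x)=\det(\hat y_1,\dots,\hat y_e,\hat x,\hat y_{d+e+1},\dots,\hat y_{2d}),\qquad e=0,\dots,d.$$
They form a basis of the affine functions, since $u_e^y$ vanishes at $y_1,\dots,y_e$ but not at $y_{e+1}$.

Call a sequence $w_1,\dots,w_M$ **$(K,y)$-stretched** if there are affine functions $g_0,\dots,g_d$ and an index $h$ such that:

1. every $g_e$ is positive on the sequence;
2. every ratio $g_e/g_{e-1}$ grows by a factor of at least $K$ from each term to the next;
3. $g_e\in\{\pm u_0^y,\dots,\pm u_d^y\}$ for all $e\ne h$.

Subsequences with properties 1 and 2 appear in Pór's universality theorem [13]. What we need in addition is property 3, with $y$ taken from outside the slice containing the sequence.

**Lemma 7.** For all positive integers $k>2d/3$, $K$ and $M$ there is $t$ with the following property. Let $p:[t]^k\to\mathbb R^d$ be an array in general position. Then there are $l\in[k]$ and positions $a^1,\dots,a^{2d},b^1,\dots,b^M\in[t]^k$ such that:

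- the $b^i$ have the same $l$-th coordinate, and apart from this no two of these positions agree in any coordinate;
- $p(b^1),\dots,p(b^M)$ is $(K,y)$-stretched, where $y=(p(a^1),\dots,p(a^{2d}))$.

*Proof.* Suppose there are counterexamples for all $t$. Subarrays of counterexamples are counterexamples. Say that two tuples of positions have the same *pattern* if, in each coordinate, their entries are ordered in the same way, including ties.

Fix finitely many integer polynomials in the coordinates of a tuple of points. By the product Ramsey theorem, there are arbitrarily large counterexamples in which the signs of these polynomials depend only on the pattern of the positions.

For given positions, the conclusion of the lemma is a first-order statement. The compactness theorem therefore gives an ordered field $\mathbb K$ and a counterexample $p:\mathbb Q^k\to\mathbb K^d$ in general position in which the sign of *every* integer polynomial depends only on the pattern.

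For nonzero $A,B\in\mathbb K$, write $A\ll B$ if $n|A|<|B|$ for every integer $n$. Write $A\asymp B$ if neither $A\ll B$ nor $B\ll A$. For values of rational functions over $\mathbb Q$, these relations also depend only on the pattern.

Fix integers $\alpha_1<\dots<\alpha_d<0<\beta_1<\dots<\beta_d$, and let $I=\mathbb Q\cap(-1,1)$.

**Step 1: diagonals.** Let $v_s=p(s,\dots,s)$ for $s\in\mathbb Q$, or the same with one fixed coordinate replaced by 0. Let $U_e$ be the function $u_e^y$ for $y=(v_{\alpha_1},\dots,v_{\alpha_d},v_{\beta_1},\dots,v_{\beta_d})$. All determinants of the $\hat v_s$ taken in increasing order have the same sign. Hence so do all the $U_e(v_s)$ with $s\in I$. For $1\le e\le d$ we claim that
$$\tau_s:=U_e(v_s)/U_{e-1}(v_s)\quad\text{satisfies}\quad\tau_s\ll\tau_{s'}\quad\text{for }s<s'\text{ in }I.\tag{2}$$

Put
$$[s,s']=\det(\hat v_{\alpha_1},\dots,\hat v_{\alpha_{e-1}},\hat v_s,\hat v_{s'},\hat v_{\beta_{e+1}},\dots,\hat v_{\beta_d}),\qquad
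\chi(s_1,s_2,s_3,s_4)=\frac{[s_1,s_3][s_2,s_4]}{[s_1,s_2][s_3,s_4]}.$$
Then $\tau_s=[\alpha_e,s]/[s,\beta_e]$, and the Plücker relation gives
$$\tau_{s'}-\tau_s=\frac{[\alpha_e,\beta_e][s,s']}{[s,\beta_e][s',\beta_e]}>0.$$
So for $s_1<s_2<s_3<s_4$ in $I$,
$$\chi(s_2,s_3,s_4,\beta_e)=\frac{\tau_{s_4}-\tau_{s_2}}{\tau_{s_3}-\tau_{s_2}},\qquad
\chi(s_1,s_2,s_3,s_4)>\frac{\tau_{s_4}-\tau_{s_2}}{\tau_{s_4}-\tau_{s_3}}.$$
The reciprocals of the two fractions sum to 1. Thus $\chi\ge2$ for some increasing quadruple, and hence for all of them. In particular $\tau_{s'}/\tau_s=\chi(\alpha_e,s,s',\beta_e)\ge2$. Inserting arbitrarily many rationals between $s$ and $s'$ proves (2).

**Step 2: choosing $l$.** Let $u_0,\dots,u_d$ be the functions of Step 1 for the main diagonal $p(s,\dots,s)$. Let $\Gamma$ be the group $\mathbb K^\times$ modulo $\asymp$. Let $G$ be the group of maps $I^k\to\Gamma$ modulo constant maps, and let $G_l$ be the subgroup given by maps that depend only on coordinate $l$. The sum of the $G_l$ is direct.

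By (2), the maps $u_i\circ p$ give $d+1$ distinct elements of $G$. By Lemma 6 there is $l$ such that $d$ of them lie in distinct cosets of $G_l$. Call these $d$ functions $u_i$ *selected*. Let $w_s=p(s,\dots,0,\dots,s)$, with the 0 in coordinate $l$.

If $u_i$ and $u_j$ are distinct and selected, then
$$(u_i/u_j)(w_s)\not\asymp(u_i/u_j)(w_{s'})\qquad\text{for }s<s'\text{ in }I.\tag{3}$$
Suppose otherwise. Then $(u_i/u_j)\circ p$ has the same class in $\Gamma$ at any $a,b\in I^k$ with $a_l=b_l$ and $a_m<b_m$ for all $m\ne l$. Any two positions in $I^k$ with equal $l$-th coordinate are related in this way to a common third position. So the class depends only on coordinate $l$, contrary to the selection.

**Step 3: comparing two bases.** Let $U_0,\dots,U_d$ be the functions of Step 1 for the sequence $(w_s)$, and expand $u_i=\sum_ec_{ie}U_e$. The $c_{ie}$ are rational functions of the $4d$ points defining the two bases. The pattern formed by these points together with $w_s$ is the same for all $s\in I$.

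If two nonzero terms $c_{ie}U_e(w_s)$ were related by $\asymp$ for one $s\in I$, they would be for all $s\in I$, contradicting (2). So one term dominates all the others, and its index $e(i)$ does not depend on $s$. Thus $u_i(w_s)\asymp c_{i,e(i)}U_{e(i)}(w_s)$ on $I$, and $u_i(w_s)$ has constant sign.

By (3), the selected functions have distinct indices $e(i)$. Put $g_{e(i)}=\pm u_i$ for these, and $g_h=\pm U_h$ for the one remaining index $h$, with signs making them positive on the $w_s$. By (2), any $M$ of the points $w_s$, $s\in I$, form a $(K,y)$-stretched sequence. Here $y$ consists of the $2d$ points of the main diagonal used above. The positions are as required, a contradiction. ∎

## 4. A short list of convex combinations

Put $J=\lfloor d/2\rfloor+2$ and $K=3dJ$. Fix $\mu$, a tuple $y$ in general position, and an integer $L\ge1$.

Each function $R=|u_i^y/u_j^y|$ with $i\ne j$ has a continuous distribution under $\mu$. Let $q_R(x)=\mu\{R\le R(x)\}$, which is uniformly distributed on $[0,1]$. Call a sequence *separated* if no $u_j^y$ vanishes on it and, for every $R$, its values of $q_R$ differ pairwise by at least $2^{-L}$.

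**Lemma 8.** There is $M=M(d)$, and there is a measurable rule assigning to each $x\in(\mathbb R^d)^J$ a list $\mathcal L(y,x)$ of $O(L^{J-1})$ points, with the following property. Every separated $(K,y)$-stretched sequence of length $M$ has distinct terms $x_1,\dots,x_J,b_0,\dots,b_d$ such that $\mathcal L(y,x)$ meets $\operatorname{conv}(b_0,\dots,b_d)$.

*Proof.* We construct a point $z$ and note that, given $y$ and $x$, there are only $O(L^{J-1})$ possibilities for it. These form the list.

**Choosing the points.** Partition $\{0,\dots,d\}\setminus\{h\}$ into blocks $B_1<\dots<B_n$ of one or two consecutive integers. Do this so that $h-1$ and $h+1$, when present, are singletons. At most $\lfloor h/2\rfloor+\lfloor(d-h)/2\rfloor+2\le J$ blocks are needed. For $j<n$ put $R_j=g_{\min B_{j+1}}/g_{\max B_j}$. On the sequence, $R_j$ is increasing and agrees with one of the functions $R$.

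By Ramsey's theorem, pass to a subsequence of length $6J$ with the following property for each $j$. The values $q<q'<q''$ of $q_{R_j}$ satisfy $q''-q'\ge q'-q$ either for all triples or for none. Mark terms
$$x_1,m_1,m_1',x_2,m_2,m_2',\dots,x_n$$
in this order, leaving an unmarked term before, between and after them. The points $b_f$ will be chosen among these unmarked terms. If $n<J$, take any other terms as $x_{n+1},\dots,x_J$.

**Choosing the weights.** Write $q=q_{R_j}$. In the first Ramsey case, $q(m_j')-q(x_j)\ge2(q(m_j)-q(x_j))$. In the second, $q(x_{j+1})-q(m_j)\ge2(q(x_{j+1})-q(m_j'))$. By separation, the interval $(q(m_j),q(m_j')]$ therefore contains one of the numbers
$$q(x_j)+2^{-i},\qquad q(x_{j+1})-2^{-i}\qquad(0\le i\le L).$$
Let $\tau_j$ be the least real number for which $\mu\{R_j\le\tau_j\}$ equals that number. Then
$$R_j(m_j)\le\tau_j\le R_j(m_j').$$
Let $z=\sum_{j\le n}\lambda_jx_j$ be the convex combination determined by
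$$\lambda_{j+1}\,g_{\min B_{j+1}}(x_{j+1})=\tau_j\,\lambda_j\,g_{\max B_j}(x_j)\qquad(j<n).\tag{4}$$
The function $g_h$ does not occur here. So $z$ is determined by $y$, $x$, boundedly many discrete choices, and one integer $i\le L$ for each $j<n$. This gives the bound on the list.

**Locating $z$.** Let $\omega_e=g_e/g_{e-1}$ and $G_e=\max_j\lambda_jg_e(x_j)$. Then $\omega_e(z)$ is within a factor $J$ of $G_e/G_{e-1}$.

The quotient $\lambda_{j+1}g_e(x_{j+1})/(\lambda_jg_e(x_j))$ increases with $e$. By (4) it equals $\tau_j/R_j(x_{j+1})\le1$ at $e=\max B_j$, and $\tau_j/R_j(x_j)\ge1$ at $e=\min B_{j+1}$. Hence the maximum $G_e$ is attained at $j$ when $e\in B_j$. The maximum $G_h$ is attained at a block next to $h$.

For each $e\in[d]$ we give an interval $I_e$ of the sequence such that $G_e/G_{e-1}$ lies between the values of $\omega_e$ at the ends of $I_e$.

- If $e-1,e\in B_j$, the ratio is $\omega_e(x_j)$. Take $I_e=\{x_j\}$.
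- If $e-1\in B_j$ and $e\in B_{j+1}$, the ratio is $\tau_j$. Take $I_e=[m_j,m_j']$.
- If $h=0$, take $I_1=\{x_1\}$. If $h=d$, take $I_d=\{x_n\}$.
- If $B_j=\{h-1\}$ and $B_{j+1}=\{h+1\}$, then $R_j=\omega_h\omega_{h+1}$ and $G_{h+1}/G_{h-1}=\tau_j$. There are two cases.
  - If $G_h$ is attained at $j$, then $G_h/G_{h-1}=\omega_h(x_j)$ and $\omega_{h+1}(m_j)\le G_{h+1}/G_h\le\omega_{h+1}(x_{j+1})$. Take $I_h=\{x_j\}$ and $I_{h+1}=[m_j,x_{j+1}]$.
  - Otherwise $G_{h+1}/G_h=\omega_{h+1}(x_{j+1})$ and $\omega_h(x_j)\le G_h/G_{h-1}\le\omega_h(m_j')$. Take $I_h=[x_j,m_j']$ and $I_{h+1}=\{x_{j+1}\}$.

The intervals $I_1,\dots,I_d$ are disjoint, appear in this order, and have marked ends. Choose unmarked terms with $b_0<I_1<b_1<\dots<I_d<b_d$. As $K=3dJ$, we obtain
$$\omega_e(b_f)\le\frac{\omega_e(z)}{3d}\quad(f<e),\qquad\qquad\omega_e(b_f)\ge3d\,\omega_e(z)\quad(f\ge e).$$
So the matrix
$$A_{ef}=\frac{g_e(b_f)\,g_f(z)}{g_e(z)\,g_f(b_f)}\qquad(0\le e,f\le d)$$
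has unit diagonal and off-diagonal entries in $(0,\frac1{3d}]$. By the Neumann series it is invertible, and $A^{-1}(1,\dots,1)^{\mathsf T}$ has positive entries.

Thus the $g_e$ form a basis of the affine functions, and there are $\xi_f>0$ with $g_e(z)=\sum_f\xi_fg_e(b_f)$ for all $e$. The same identity then holds for every affine function, so $z\in\operatorname{conv}(b_0,\dots,b_d)$. ∎

## 5. Proof of Theorem 1

Let $k=\lfloor2d/3\rfloor+1$, and let $\Theta$ be the larger root of
$$(\Theta-k)(\Theta-J-2)=k-1.\tag{5}$$
Then $k<\Theta<k+4$, because $4(k+2-J)\ge4k-2d>k-1$.

**Proposition 9.** Let $\mu$ be an absolutely continuous probability measure. Let $F$ be a random Borel set with finitely many values, and let $\rho=\mathbb E\mu(F)>0$. Then some point $z$ has
$$\mathbb E\operatorname{dep}_F(z)\ge c\rho^\Theta/\log^{J-1}(2/\rho).$$

With Lemma 5 this gives $f_d(r)=O(r^{\Theta-1}\log^{J+4}r)$, which implies Theorem 1.

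*Proof.* Let $\pi$ be the law of $F$.

**Step 1: an extremal rectangle.** This is a density-increment step of the kind used in [10]. Consider unions $A$ of atoms of the finite algebra generated by the values of $F$, and subfamilies $\mathcal B$ of these values, both of positive measure. Let $\rho(A,\mathcal B)$ be the probability that $x\in F$, for independent $x\sim\mu(\cdot\mid A)$ and $F\sim\pi(\cdot\mid\mathcal B)$.

Choose $A$ and $\mathcal B$ maximizing $\mu(A)\pi(\mathcal B)\rho(A,\mathcal B)^\Theta$. The maximum is at least $\rho^\Theta$, so $\rho(A,\mathcal B)\ge\rho$. The original expected depth is at least $\mu(A)\pi(\mathcal B)$ times the expected depth for the conditioned measures. So it suffices to treat the conditioned measures, and we may assume
$$\mu(A)\,\pi(\mathcal B)\,\rho(A,\mathcal B)^\Theta\le\rho^\Theta\quad\text{for all }A,\mathcal B.\tag{6}$$

**Step 2: dependent random choice** (see [6]). For a tuple $(F_1,\dots,F_k)$ put
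$$Z=\bigcap_iF_i,\qquad Z_l=\bigcap_{i\ne l}F_i,\qquad m=\rho^k+\rho\sum_l\mu(Z_l).$$
Let $c_0=1/(16(k+1))$, and call the tuple *small* if $\mu(Z)<2c_0m$.

Let $D(x)=\pi\{F:x\in F\}$ and $S=\int D^k\,d\mu$. By Hölder's inequality, $\rho^k\le S$ and $\rho\int D^{k-1}d\mu\le S$. So $\mathbb Em\le(k+1)S$ under $\pi^k$.

Let $b(x)$ be the probability that the tuple is small and $x\in Z$. Then $\int b\,d\mu\le2c_0\mathbb Em\le S/8$. So some $x_0$ satisfies $D(x_0)^k-4b(x_0)\ge\rho^k/2$. Let $\pi'=\pi(\cdot\mid x_0\in F)$. Then
$$D(x_0)\ge\rho/2,\qquad\pi'\le2\pi/\rho,\tag{7}$$
and a tuple drawn from $(\pi')^k$ is small with probability at most $1/4$. From now on, sets are drawn from $\pi'$.

**Step 3: removing popular points.** Let $\beta(x)=\pi'\{F:x\in F\}$. By (6) and (7), $\mu\{\beta>s\rho\}\le2\rho^{-1}s^{-\Theta}$ for all $s>0$. Put $T=C\rho^{-1/(\Theta-k)}$ and $X=\{\beta\le T\rho\}$. Summing over $s=2^iT$, and taking $C$ large, we get
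$$\mathbb E\mu(Z\setminus X)=\int_{\beta>T\rho}\beta^k\,d\mu=O(\rho^{k-1}T^{k-\Theta})\le c_0\rho^k/4.$$
Call a tuple *good* if $\mu(Z\cap X)\ge c_0m$. By Markov's inequality and Step 2, a tuple is good with probability at least $1/2$.

Give each good tuple the measure $\mu(\cdot\mid Z\cap X)$, and every other tuple the zero measure. Let $\nu_F$ be the average of this measure given $F_1=F$, and let $\nu=\int\nu_F\,d\pi'(F)$. By symmetry, conditioning on $F_l=F$ gives the same $\nu_F$ for every $l$. We have two bounds:
$$\nu_F\le B\mu|_F\ \text{ with }B=C\rho^{J+1-\Theta},\qquad\qquad\nu_F\le\frac{\sigma}{c_0\rho}.\tag{8}$$
For the first, the density of $\nu_F$ on $F\cap X$ is at most $\beta^{k-1}/(c_0\rho^k)\le T^{k-1}/(c_0\rho)$, and we use (5). In the second, $\sigma$ is the average of $\mu(\cdot\mid Z_1)$, taken as zero when $\mu(Z_1)=0$. That bound holds because good tuples have $\mu(Z\cap X)\ge c_0\rho\,\mu(Z_1)$. The measure $\sigma$ has mass at most 1 and does not depend on $F$.

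**Step 4: a random array.** Take $M$ from Lemma 8 and $t$ from Lemma 7. Draw independent sets $F_{l,i}$ for $l\in[k]$ and $i\in[t]$. By Jensen's inequality, applied once in each coordinate, all $t^k$ tuples $(F_{1,a_1},\dots,F_{k,a_k})$ are good with probability at least $2^{-t^k}$.

For each good tuple independently draw a point $p(a)$ from its measure. When all tuples are good, the array is almost surely in general position, so Lemma 7 applies. There are boundedly many choices of $l$ and of the positions. Hence one fixed choice works with probability at least $c$.

For this choice, the tuples at $b^1,\dots,b^M$ share one set $F$. All other sets in the tuples at the chosen positions are independent of $F$ and of one another. Consequently
$$\int(\nu^{2d}\times\nu_F^M)\{(y,w):w\text{ is }(K,y)\text{-stretched}\}\,d\pi'(F)\ge c.$$
In this formula $y$ is independent of $F$.

By (8), the sequences $w$ that are not separated have measure $O(B2^{-L})$. This is below $c/2$ for some $L=O(\log(2/\rho))$. Apply Lemma 8 to the remaining sequences, and fix the most likely positions of the $x_j$ and $b_f$ in the sequence. With a smaller $c$,
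$$c\le\iiint\sum_{z\in\mathcal L(y,x)}\nu_F^{d+1}\{b:z\in\operatorname{conv}b\}\;d\nu_F^J(x)\,d\nu^{2d}(y)\,d\pi'(F).$$
Bound each summand by (1). Replace $\nu_F^J$ by $\sigma^J$ using (8), and $\pi'$ by $\pi$ using (7). Now $(y,x)$ is independent of $F$, so
$$c\le C\,B\,\rho^{-J}\rho^{-1}L^{J-1}\sup_z\mathbb E_\pi\operatorname{dep}_F(z).$$
Since $B\rho^{-J-1}=O(\rho^{-\Theta})$, the proposition follows. ∎

## 6. Proof of Theorem 2

Take the admissible $\eta=N^{-C}$ and rescale. Then $\mu$ is supported on the unit cube and has density at most $\Lambda=N^{O(1)}$. Put $A=2+\sqrt{\log(r\Lambda)}$ and $j=\lceil d/2\rceil$.

Let $\mu(F)=1/r$. Choose a convex body $D$ in the cube for which $\mu(F\cap D)^A/\operatorname{vol}D$ is at least half its supremum. Compare with the whole cube, and use $\operatorname{vol}D\ge\mu(F\cap D)/\Lambda$. This gives $(r\mu(F\cap D))^{A-1}\ge1/(2r\Lambda)$. Hence
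$$\nu_F:=\mu(\cdot\mid F\cap D)\le re^{O(A)}\mu|_F.\tag{9}$$

By John's theorem, choose affine coordinates in which $D$ lies between the balls of radii $1/d$ and $1$ about the origin. We use these coordinates unless stated otherwise. By the choice of $D$, a slab of width $\varepsilon$ has $\nu_F$-measure at most $(C\varepsilon)^{1/A}$. Let $v$ be the unit vector parallel to the original basis vector $\mathbf e_d$. Its original length lies between $\frac12\operatorname{vol}D\ge e^{-O(A^2)}$ and $d$.

Draw $2d+2$ independent points from $\nu_F$. With probability at least $1/2$, each lies at distance at least $e^{-CA}$ from all proper flats spanned by earlier points, with or without the direction $v$. In that case, any $d+1$ vectors among their lifts and $(0,v)$ have determinant at least $e^{-O(A)}$ in absolute value.

The lifts of the first $d+1$ points and $(0,v)$ satisfy a linear relation whose coefficients are such determinants. Put the smaller sign class of points on the left:
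$$\sum_i\lambda_i\hat x_i+t\,(0,v)=\sum_f\xi_f\hat b_f,\qquad\xi_f>0.$$
There are at most $j$ points on the left. Add small multiples of the relations that express further sample points in terms of the first $d+1$, until the right side has exactly $d+1$ points. After normalizing, $\sum\lambda_i=\sum\xi_f=1$, all $\xi_f\ge e^{-O(A)}$, and $|\lambda_i|,|t|\le e^{O(A)}$.

So $\operatorname{conv}(b_0,\dots,b_d)$ contains a ball of radius $e^{-O(A)}$ about $\sum\lambda_ix_i+tv$. We can therefore round without leaving this simplex. Round all but one of the $\lambda_i$ to multiples of $e^{-CA}$, keeping the sum equal to 1. Round $tv$ to $n2^{-m}\mathbf e_d$, with integers $|n|\le e^{O(A)}$ and $|m|=O(A^2)$.

The rounded point belongs to a list of $e^{O(A)}$ points that depends only on $j$ of the samples, and not otherwise on $F$. Now let $F$ be random. Fix the most likely positions of the $x_i$ and $b_f$, and apply (1) and (9) as at the end of Section 5:
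$$c\le\big(re^{O(A)}\big)^{j+1}\sup_z\mathbb E\operatorname{dep}_F(z).$$
Lemma 5 with $W=r^je^{O(A)}$ completes the proof. ∎

## 7. Lower bounds

### Proof of Theorem 3

We use a quadratic lift as in [3], with thin slabs in place of hyperplanes. Let $r$ be large, $\delta=4(s+2)/r$ and $n=\lceil r^{s+1}\rceil$. Let
$$V=\tfrac1n\big([n]^s\times[(s+2)n]\big),\qquad\phi(x,y)=\big(x,\ y,\ (x_ix_j)_{i\le j},\ (x_iy)_i\big).$$
The map $\phi$ has $(s^2+5s+2)/2$ coordinates, and $n^2\phi(V)$ has positive integer coordinates of size $r^{O(1)}$. Let $X$ be a weak $\frac1r$-net for $\phi(V)$. For uniform $(a,b)\in[0,1]^s\times[0,1]$ put
$$S=\{(x,y)\in V:0<y-a\cdot x-b\le\delta\}.$$

Suppose $z\in\operatorname{conv}\phi(Q)$ with $Q\subset S$. Then $z=\mathbb E\phi(\xi,\upsilon)$ for a random point $(\xi,\upsilon)$ of $Q$. The point $z$ determines the means $\bar\xi$ and $\bar\upsilon$, the covariance matrix $\Sigma$ of $\xi$, and the vector $\kappa=\operatorname{Cov}(\xi,\upsilon)$.

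If $\Sigma$ is invertible, let $E_z=\{x:(x-\bar\xi)^{\mathsf T}\Sigma^{-1}(x-\bar\xi)\le s\}$. This quadratic form has mean $s$ at $\xi$. Otherwise let $E_z$ be the proper flat $\bar\xi+\operatorname{im}\Sigma$. In both cases $Q$ contains a point $(x,y)$ with $x\in E_z$. The set $E_z$ contains a fraction $O(\sqrt{\det\Sigma}+1/n)$ of the grid $\frac1n[n]^s$.

When $\Sigma$ is invertible, the Cauchy–Schwarz inequality and the definition of $S$ give
$$\|\Sigma^{-1/2}(\kappa-\Sigma a)\|\le\delta,\qquad|\bar\upsilon-a\cdot\bar\xi-b|\le\delta.$$
So a fixed $z$ lies in $\operatorname{conv}\phi(S)$ with probability $O(\delta^{s+1}/\sqrt{\det\Sigma})$.

For each $z\in X\cap\operatorname{conv}\phi(S)$, delete from $S$ all points with $x\in E_z$. The convex hull of the lifts of the remaining points misses $X$. The expected fraction of deleted values of $x$ is $O(|X|(\delta^{s+1}+1/n))=O(|X|r^{-s-1})$.

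If that fraction were ever at most $1/2$, then at least $\frac12n^s\lfloor\delta n\rfloor\ge|V|/r$ points would remain. This is impossible, so $|X|=\Omega(r^{s+1})$. ∎

### Proof of Theorem 4

Let $m\ge3$, $q=m^2$ and $V=[2q]^m$. For $i<j$, and for $v\in V$ with $\min(v_i,v_j)=1$ and $\max(v_i,v_j)\le q$, take the progression
$$\{v+t(\mathbf e_i+\mathbf e_j):0\le t<q\}.$$
Put $r_m=4(2q)^{m-1}$, so that $|V|/r_m=q/2$. There are at least $\binom m2r_m/8$ progressions, and they lie on distinct lines. These lines meet only at integer points, since the non-integer coordinates of any other point determine the direction of the line.

Choose a generic linear map $\Pi:\mathbb R^m\to\mathbb R^2$. It is injective on $V$ and sends our lines to distinct non-vertical lines. Three image lines have a common point only if the original lines do. To see this, first project generically to $\mathbb R^3$, which creates no new intersections. There, the directions of lines meeting three non-concurrent lines form a null set.

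Choose distinct positive integers $n_{ij}$. For small $\varepsilon>0$, let $P=\phi(V)$, where
$$\phi(v)=\Pi v+\Big(0,\ \sum_{i<j}\varepsilon^{n_{ij}}v_iv_j\Big).$$
Give a progression in direction $\mathbf e_i+\mathbf e_j$ the *weight* $\omega=\varepsilon^{n_{ij}}$.

**Claim.** The following holds for small $\varepsilon$. Let $Q_1,Q_2,Q_3$ be distinct progressions, in order of nondecreasing weight, and let $z$ lie in all three sets $\operatorname{conv}\phi(Q_i)$. Then they share a point $v$, and $z\notin\operatorname{conv}\phi(Q_3\setminus\{v\})$.

For small $\varepsilon$, the three hulls meet only if the segments $\operatorname{conv}\Pi Q_i$ do. This gives the common point $v$. The three directions are then distinct, so $\omega_1,\omega_2=o(\omega_3)$ as $\varepsilon\to0$.

Move the origin to $\phi(v)$. There are linear functions $\ell_i(x,y)=y-s_ix$ such that $\ell_i$ equals $\omega_it^2$ at the image of the point of $Q_i$ that is $t$ steps from $v$. The slopes $s_i$ tend to distinct limits, so $\ell_3$ is a combination of $\ell_1$ and $\ell_2$ with bounded coefficients. Since $0\le\ell_i(z)\le q^2\omega_i$ for $i=1,2$, we get $\ell_3(z)=o(\omega_3)$. But $\ell_3\ge\omega_3$ on $\phi(Q_3\setminus\{v\})$. This proves the claim.

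Let $X$ be a weak $\frac1{r_m}$-net for $P$. We mark pairs consisting of a progression and one of its points. For each $z\in X$, consider the progressions $Q$ with $z\in\operatorname{conv}\phi(Q)$. Mark all points of the two lightest, or of all of them if there are fewer than two. In each of the others, mark the common point $v$ given by the claim. This marks at most $2q+\binom m2\le3q$ pairs.

For every progression, the convex hull of the images of its unmarked points misses $X$. So more than $q/2$ of its points are marked. Hence
$$|X|\ge\binom m2\frac{r_m}{48}.$$

For general large $r$, take the largest $m$ with $r_m\le r$, so that $m=\Theta(\log r/\log\log r)$. The union of $\lfloor r/r_m\rfloor$ translates of $P$ with disjoint convex hulls needs $\Omega(m^2r)$ net points. ∎

## References

1. N. Alon, I. Bárány, Z. Füredi, D. Kleitman. Point selections and weak ε-nets for convex hulls. *Combin. Probab. Comput.* 1 (1992).
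2. N. Alon, G. Kalai, J. Matoušek, R. Meshulam. Transversal numbers for hypergraphs arising in geometry. *Adv. Appl. Math.* 29 (2002).
3. S. Bhore, R. Browne, D. W. Zheng. Strong lower bounds for weak epsilon-nets. arXiv:2610.40982.
4. B. Bukh, J. Matoušek, G. Nivasch. Lower bounds for weak epsilon-nets and stair-convexity. *Israel J. Math.* 182 (2011).
5. B. Chazelle, H. Edelsbrunner, M. Grigni, L. Guibas, M. Sharir, E. Welzl. Improved bounds on weak ε-nets for convex sets. *Discrete Comput. Geom.* 13 (1995).
6. J. Fox, B. Sudakov. Dependent random choice. *Random Structures Algorithms* 38 (2011).
7. P. Frankl. On the trace of finite sets. *J. Combin. Theory Ser. A* 34 (1983).
8. D. Haussler, E. Welzl. ε-nets and simplex range queries. *Discrete Comput. Geom.* 2 (1987).
9. C. Keller, S. Smorodinsky, G. Tardos. Improved bounds on the Hadwiger–Debrunner numbers. *Israel J. Math.* 225 (2018). arXiv:1512.04026.
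10. Z. Kelley, S. Lovett, R. Meka. Explicit separations between randomized and deterministic number-on-forehead communication. *STOC* 2024.
11. A. Kupavskii. The VC-dimension of k-vertex d-polytopes. *Combinatorica* 40 (2020). arXiv:2004.04841.
12. J. Matoušek, U. Wagner. New constructions of weak ε-nets. *Discrete Comput. Geom.* 32 (2004).
13. A. Pór. Universality of vector sequences and universality of Tverberg partitions. arXiv:1805.07197.
14. N. Rubin. An improved bound for weak epsilon-nets in the plane. *J. ACM* 69 (2022).
15. N. Rubin. Stronger bounds for weak epsilon-nets in higher dimensions. *Discrete Comput. Geom.* (2026). arXiv:2104.12654.
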